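\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand\Ex{{\mathbb E}}
\newcommand\Prob{{\mathbb P}}
\newcommand\Normal{{\mathcal N}}
\newcommand\R{{\mathbb R}}
\newcommand\Hp{{\mathbb H}}
\newcommand\En{{\mathcal E}}
\newcommand\G{{\mathcal G}}
\newcommand\dto{\overset{d}{\to}}
\newcommand\norm[1]{\|#1\|}
\newcommand\bra[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Central limit theorems for Gaussian beta ensembles under optimal conditions on the test function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nakano, Trinh and Trinh diagonalized the Gaussian fluctuations of polynomial statistics of Gaussian beta ensembles when $\beta N$ is constant. We show that their central limit theorem holds exactly for the functions that are square integrable with respect to the limiting measure. We then treat all lower temperatures with $\beta\le2$. The variance of a linear statistic is at most an absolute constant times $\beta^{-1}$ times the squared $H^{1/2}$ seminorm of the test function. This gives the central limit theorem for every $H^{1/2}$ function, spectral edges included, whenever $\beta N\to\infty$. For every fixed $\beta\ge4$, that conclusion is false.
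\end{abstract}

\section{Introduction}
The Gaussian beta ensemble with parameter $\beta>0$ is the random vector with density
\begin{equation}\label{GbE}
\frac1{Z_N}\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_{i=1}^Ne^{-\lambda_i^2/2},\qquad(\lambda_1,\dots,\lambda_N)\in\R^N.
\end{equation}
Its coordinates are the eigenvalues, in random order, of the tridiagonal matrix of Dumitriu and Edelman \cite{DE}. Let $L_N=\frac1N\sum_i\delta_{\lambda_i}$, write $\bra{\mu,f}=\int f\,d\mu$, and put
\[
S(f)=\sum_{i=1}^Nf(\lambda_i)=N\bra{L_N,f},\qquad c=\beta N/2.
\]

When $c$ is fixed (the high temperature regime), $L_N$ converges to the probability measure $\nu_c$ with density
\begin{equation}\label{nuc}
\nu_c(x)=\mathrm{const}\times e^{-x^2/2}\,\Big|\int_0^\infty t^{c-1}e^{-t^2/2+ixt}dt\Big|^{-2}.
\end{equation}
Its monic orthogonal polynomials are the associated Hermite polynomials, given by $p_0=1$, $p_1=x$ and $p_{n+1}=xp_n-(n+c)p_{n-1}$. Let $\tilde p_n$ be the orthonormal ones. The main theorem of \cite{NTT} says that the statistics of the primitives of the $p_n$ have independent Gaussian limits. Equivalently, for every polynomial $f$,
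\begin{equation}\label{CLT-high}
\sqrt N\big(\bra{L_N,f}-\bra{\nu_c,f}\big)\dto\Normal(0,\sigma_c^2(f)),\qquad
\sigma_c^2(f)=\sum_{n\ge0}\frac{a_n(f)^2}{n+1}.
\end{equation}
Here $a_n(f)=-\int f\,(\tilde p_n\nu_c)'dx$, which equals $\bra{\nu_c,f'\tilde p_n}$ for polynomials.

When $c\to\infty$, the points $\lambda_i/\sqrt c$ follow the semicircle law on $[-2,2]$. For $f\in C_c^\infty(\R)$, Johansson \cite{J} (for fixed $\beta$) and Trinh \cite{T} (whenever $\beta N\to\infty$) proved that
\begin{equation}\label{CLT-low}
\sqrt\beta\sum_{i=1}^N\Big(f(\lambda_i/\sqrt c)-\Ex f(\lambda_i/\sqrt c)\Big)\dto\Normal(0,v(f)),\qquad v(f)=\frac12\sum_{n\ge1}nf_n^2,
\end{equation}
where $f_n=\frac2\pi\int_0^\pi f(2\cos\theta)\cos n\theta\,d\theta$.

This paper asks for which $f$ these two limit theorems hold. We first recall what is known. At high temperature, central limit theorems (CLTs) are available for $C^1$ functions with derivative of polynomial growth \cite{NT,T}. For smooth test functions they are also known for general potentials \cite{DGM,HL}. Delgadino, Gvalani and Rosenzweig \cite{DGR} recently obtained static and dynamical CLTs for log and Riesz gases in this regime, by comparing the gas with a product measure. Mesoscopic statistics for $1/N\ll\beta\le1$ are studied in \cite{DGLP}.

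For fixed $\beta$, Johansson conjectured that finiteness of the limiting variance is the only condition needed \cite[Remark 2.5]{J}. The corresponding class consists of the functions with
\[
[f]^2:=\iint_{\R^2}\Big|\frac{f(x)-f(y)}{x-y}\Big|^2dx\,dy<\infty
\]
(see Remark~\ref{rem:optimal}). For $\beta=2$ and for Wigner matrices we refer to \cite{SW,LS}. For general $\beta$, the strongest statement we know is in Zhang's preprint \cite{Z}. It concerns fixed $\beta$ and functions in $H^{1/2+\varepsilon}$ supported inside $(-2,2)$. For \emph{circular} ensembles, the exponent $1/2$ was reached for $\beta\le2$ by Gorbunov \cite{G}, using Jack polynomials, and a counterexample for $\beta=4$ was given by Lambert \cite[Remark 1.3]{L}, building on \cite{JM}.

Our first result identifies the exact range of validity of \eqref{CLT-high}.

\begin{theorem}\label{thm:high}
Let $\beta N=2c$ with $c>0$ fixed, and let $f\colon\R\to\R$ be a Borel function.
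\begin{itemize}
\item[\rm(i)] If $f\in L^2(\nu_c)$, then $\sigma_c^2(f)<\infty$ and \eqref{CLT-high} holds.
\item[\rm(ii)] If $f\notin L^2(\nu_c)$, then $\sqrt N(\bra{L_N,f}-b_N)$ is not tight for any constants $b_N$.
\end{itemize}
\end{theorem}

Part (i) is contained in Theorem~\ref{thm:process}, which deals with beta Dyson's Brownian motions. The next theorem is the main result. It covers all temperatures between the high temperature regime and $\beta=2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for all $N\ge2$, all $0<\beta\le2$ and all $f$ with $[f]<\infty$,
\begin{equation}\label{main}
\Var S(f)\le\frac C\beta\,[f]^2.
\end{equation}
If $\beta=\beta_N\le2$ and $\beta N\to\infty$, then \eqref{CLT-low} holds for every real $f$ with $[f]<\infty$.
\end{theorem}

Thus Johansson's conjecture, for the class $[f]<\infty$, is true for the Gaussian ensembles with $\beta\le2$. There is no loss of $\varepsilon$, no restriction to the bulk, and $\beta$ may tend to zero. Since $[f]$ is invariant under affine changes of variable, \eqref{main} applies on every scale. The conjecture does not extend to all $\beta$.

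\begin{theorem}\label{thm:false}
Fix $\beta\ge4$. There is a real continuous function $f$, supported in $[-1,1]$ and with $[f]<\infty$, such that $\sum_if(\lambda_i/\sqrt c)-b_N$ is not tight for any constants $b_N$.
\end{theorem}

We do not decide the range $2<\beta<4$.

Section 2 collects correlation inequalities for $\beta\le2$. Section 3 proves Theorem~\ref{thm:main}. The inequalities control the quadratic term of the loop equation by exactly the $H^{1/2}$ seminorm, and the linear term is inverted in the upper half plane. Sections 4 and 5 prove Theorems~\ref{thm:high} and \ref{thm:false}.

\section{Negative correlation}
In this section $0<\beta\le2$. The arguments are continuous versions of known ones. The induction in Lemma~\ref{lem:neg} is Oppenheim's \cite{O}. The other inequalities have discrete counterparts in the theory of log-concave (Lorentzian) polynomials \cite{ALOV,BH,KO,AJKPV}. The arXiv listing of \cite{Z} also names Lorentzian polynomials as a tool for the present problem, and we claim no priority for that connection.

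Let $w$ be an almost everywhere positive function on $\R$ with finite moments of all orders. Let $(x_1,\dots,x_n)$ have density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_iw(x_i)$. Conditioning on some coordinates gives a law of the same kind. For complex variables, $\Var X=\Ex|X-\Ex X|^2$.

\begin{lemma}\label{lem:neg}
If $n\ge2$, $f$ is real and $\Ex f(x_1)^2<\infty$, then $\Cov(f(x_1),f(x_2))\le0$.
\end{lemma}
\begin{proof}
We may assume that $f$ is bounded. Let $n=2$, and subtract a constant so that $\int fw\,dx=0$. Then
\[
\iint f(x)f(y)|x-y|^\beta w(x)w(y)\,dx\,dy\le0.
\]
For $\beta<2$ this follows from $|x|^\beta=C_\beta\int_0^\infty(1-\cos tx)t^{-1-\beta}dt$, and for $\beta=2$ from expanding the square. Hence $\Cov(f(x_1),f(x_2))\le\Ex f(x_1)f(x_2)\le0$.

For $n\ge3$, let $Rf(x)=\Ex[f(x_2)\mid x_1=x]$. This is a self-adjoint contraction on $L^2$ of the law of $x_1$. The induction hypothesis, applied conditionally on $x_3$, gives $\Ex f(x_1)f(x_2)\le\Ex(Rf(x_3))^2$, that is, $R\le R^2$. So the spectrum of $R$ lies in $[-1,0]\cup\{1\}$. If $Rf=f$, then $f(x_1)=f(x_2)$ almost surely, so $f$ is constant. Therefore $R\le0$ on functions of mean zero.
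\end{proof}

\begin{lemma}\label{lem:three}
The following hold.
\begin{itemize}
\item[\rm(i)] $\Var\sum_if(x_i)\le n\,\Ex|f(x_1)|^2$.
\item[\rm(ii)] If $F$ is symmetric and square integrable, and $F_1$ is a function of $x_2,\dots,x_n$, then $\Var F\le n\,\Ex|F-F_1|^2$.
\item[\rm(iii)] If $g\ge0$, then $\Ex\prod_ig(x_i)\le(\Ex g(x_1))^n$.
\end{itemize}
\end{lemma}
\begin{proof}
We may take all functions real. Part (i) is immediate from Lemma~\ref{lem:neg}.

(ii) Let $v_m=\Var\Ex[F\mid x_1,\dots,x_m]$. For $1\le m<n$, condition on $x_1,\dots,x_{m-1}$ and put
\[
H=\Ex[F\mid x_1,\dots,x_{m+1}]-\Ex[F\mid x_1,\dots,x_{m-1}],\qquad f(x_m)=\Ex[H\mid x_1,\dots,x_m].
\]
By symmetry, the Cauchy--Schwarz inequality and Lemma~\ref{lem:neg},
\[
2\Ex f(x_m)^2=\Ex\big[H\,(f(x_m)+f(x_{m+1}))\big]\le(\Ex H^2)^{1/2}\big(2\Ex f(x_m)^2\big)^{1/2}.
\]
Thus $v_{m+1}-v_{m-1}\ge2(v_m-v_{m-1})$, and the sequence $v_m$ is convex. Hence $v_n\le n(v_n-v_{n-1})=n\,\Ex\Var(F\mid x_2,\dots,x_n)$, which gives (ii).

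(iii) By approximation, assume that $g=1+h$ is bounded above and away from zero. For $0\le t\le1$ let $\phi(t)=\Ex\prod_i(1+th(x_i))$. Lemma~\ref{lem:neg}, for the weight $(1+th)w$ and the function $h/(1+th)$, gives $\phi\phi''\le\frac{n-1}n(\phi')^2$. So $\phi^{1/n}$ is concave, and $\phi(1)^{1/n}\le1+\phi'(0)/n=\Ex g(x_1)$.
\end{proof}

We return to the ensemble \eqref{GbE}, with $N\ge2$. Let $\mu=\mu_N$ denote both the law of $\lambda_1$ and its density, which is continuous and positive. Write the density of $(\lambda_1,\lambda_2)$ as
\[
(1-T(x,y))\,\mu(x)\mu(y).
\]
The function $T$ is continuous and symmetric, and $T(x,x)=1$. We also regard it as an integral operator on $L^2(\mu)$.

\begin{lemma}\label{lem:T}
We have $|T(x,y)|\le1$, $\norm T_{\rm op}\le\frac1{N-1}$, and $\int T(x,y)^2d\mu(y)\le\frac1{N-1}$ for every $x$. If $h$ is bounded and symmetric, and $\int h(x,y)\,d\mu(y)=0$ for every $x$, then
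\begin{equation}\label{quad}
\Var\sum_{i\ne j}h(\lambda_i,\lambda_j)\le12N(N-1)\iint|h|^2d\mu\,d\mu.
\end{equation}
\end{lemma}
\begin{proof}
For real $f$, the quadratic form $(f,Tf)$ equals $-\Cov(f(\lambda_1),f(\lambda_2))$. It is nonnegative by Lemma~\ref{lem:neg}. It is at most $\norm f^2/(N-1)$ because $\Var S(f)\ge0$. So $T$ is a continuous positive semidefinite kernel with unit diagonal. The Cauchy--Schwarz inequality for this kernel gives $|T|\le1$ and $|Tf(x)|^2\le(f,Tf)\le\norm f^2/(N-1)$. This proves the first three claims.

By Lemma~\ref{lem:three}(ii), the variance in \eqref{quad} is at most $4N\Ex|Y|^2$, where $Y=\sum_{j\ge2}h(\lambda_1,\lambda_j)$. Condition on $\lambda_1=x$, and put $I(x)=\int|h(x,y)|^2d\mu(y)$. The conditional variance of $Y$ is at most $2(N-1)I(x)$, by Lemma~\ref{lem:three}(i) and $1-T\le2$. The conditional mean is $-(N-1)\int T(x,y)h(x,y)\,d\mu(y)$, and its squared modulus is at most $(N-1)I(x)$. Adding these bounds gives \eqref{quad}.
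\end{proof}

\section{The case $\beta\le2$}
In this section $N\ge2$, $0<\beta\le2$, and $C$ denotes absolute constants. Put
\[
\gamma=\frac{\beta(N-1)}2,\qquad\omega=2\gamma\mu,\qquad\tau=\frac N{2\gamma}\le\frac2\beta.
\]
In this notation, Lemma~\ref{lem:three}(i) reads
\begin{equation}\label{L2}
\Var S(f)\le\tau\int|f|^2d\omega.
\end{equation}

\subsection{Loop equation}
Let $\psi\colon\R\to\mathbb C$ be smooth, and bounded together with all its derivatives. Write $D\psi(x,y)=\frac{\psi(x)-\psi(y)}{x-y}$, and define
\begin{align*}
\Theta\psi(x)&=x\psi(x)-\int D\psi(x,y)\,d\omega(y),\\
\En(\psi)&=\int(|\psi|^2+|\psi'|^2)\,d\omega+\iint|D\psi|^2d\omega\,d\omega,\\
A_\psi&=\sum_i\big(\psi'(\lambda_i)-\lambda_i\psi(\lambda_i)\big)+\beta\sum_{i<j}D\psi(\lambda_i,\lambda_j).
\end{align*}
The density \eqref{GbE} is absolutely continuous in each variable. So, for smooth $U$ whose derivatives have polynomial growth, integration by parts gives the loop equation (cf.\ \cite{J,LLW})
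\begin{equation}\label{loop}
\Ex[A_\psi U]=-\Ex\sum_i\psi(\lambda_i)\,\partial_iU.
\end{equation}
In particular, $\Ex A_\psi=0$.

\begin{lemma}\label{lem:loop}
We have $\Ex|A_\psi|^2\le\tau\En(\psi)$ and $\Var S(\Theta\psi)\le20\,\tau\En(\psi)$.
\end{lemma}
\begin{proof}
It suffices to treat real $\psi$. Differentiation gives
\[
-\sum_i\psi(\lambda_i)\partial_iA_\psi=-A_{\psi\psi'}+S(\psi^2+\psi'^2)+\beta\sum_{i<j}D\psi(\lambda_i,\lambda_j)^2.
\]
The first claim follows from \eqref{loop} with $U=A_\psi$, and from $1-T\le2$.

Let $h$ be the orthogonal projection of $D\psi$, in $L^2(\mu\otimes\mu)$, onto the kernels with mean zero in each variable. Then
\[
S(\Theta\psi)=S(\psi')-A_\psi+\frac\beta2\sum_{i\ne j}h(\lambda_i,\lambda_j)+\mathrm{const}.
\]
The first two terms each have variance at most $\tau\En(\psi)$. By \eqref{quad}, the third has variance at most $3\beta\tau\iint|D\psi|^2d\omega\,d\omega\le6\tau\En(\psi)$. Finally, $(2+\sqrt6)^2<20$.
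\end{proof}

For $z=s+i\eta$ in the upper half plane $\Hp$, set
\[
\psi_z(x)=\frac1{z-x},\qquad g(z)=\int\frac{d\omega(x)}{x-z},\qquad q(z)=z+g(z).
\]
Since $D\psi_z(x,y)=\psi_z(x)\psi_z(y)$, we have
\begin{equation}\label{eigen}
\Theta\psi_z=q(z)\psi_z-1.
\end{equation}
Define $g_0$ and $q_0$ in the same way from the semicircle density $\omega_0(x)=\frac1\pi\sqrt{(4\gamma-x^2)_+}$. Then
\[
q_0^2=z^2-4\gamma,\qquad|q_0|\ge\im q_0=\eta+\im g_0,\qquad|q_0|^2\ge2\sqrt\gamma\,\eta.
\]
With $\kappa=1+\gamma^{1/6}$, these relations give
\begin{equation}\label{kappa}
|q_0|\ge\kappa\ \text{ if }\ \eta|q_0|\ge12,\qquad\qquad\eta\kappa\le C\ \text{ if }\ \eta|q_0|\le48.
\end{equation}
Let $\G=\{z\in\Hp:\eta|q_0(z)|\ge12\}$. Part (i) of the next lemma is a local law for the mean measure. It is obtained from the loop equation, as in \cite{BMP}.

\begin{lemma}\label{lem:local}
The following hold.
\begin{itemize}
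\item[\rm(i)] On $\G$, we have $|g-g_0|\le\frac12\im g_0$, and hence $|q|\ge\frac12|q_0|$.
\item[\rm(ii)] On $\R$, we have $\omega\le C(\omega_0+\kappa)$. Hence $\im g\le C(\im g_0+\kappa)$ on $\Hp$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Put $G=\int\psi_z\,d\mu=-g/(2\gamma)$. The identity $\Ex A_{\psi_z}=0$ reads
\[
\gamma G^2-zG+1=-\int\psi_z^2\,d\mu+\gamma\iint\psi_z(x)\psi_z(y)T(x,y)\,d\mu(x)d\mu(y).
\]
By Lemma~\ref{lem:T}, the right side has modulus at most $2\int|\psi_z|^2d\mu$. Multiplying by $4\gamma$ gives
\[
|q-q_0|\,|q+q_0|\le4\im g/\eta.
\]
As $|q+q_0|\ge\im g$, we get $|q-q_0|\le4/\eta$. On $\G$ this implies $|q+q_0|\ge|q_0|$, and then $|g-g_0|\le\frac13\im g$. Thus $\im g\le\frac32\im g_0$, and (i) follows.

(ii) Take $U=S(u)$ in \eqref{loop}, with $u$ smooth. By Lemma~\ref{lem:loop} and \eqref{L2},
\[
\Big|\int\psi u'\,d\omega\Big|\le\En(\psi)^{1/2}\norm u_{L^2(\omega)}.
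\]
Choose $\psi=\psi_z$ and $u=\overline{\psi_z}\chi$, where $\chi$ increases smoothly from $0$ to $1$ on an interval shrinking to $s$. Put $I=\int|\psi_z|^2d\omega=\im g/\eta$. Then $\En(\psi_z)\le I(1+\eta^{-2}+I)$, and in the limit we obtain
\[
\eta^{-2}\omega(s)\le I\eta^{-1}+I(1+\eta^{-2}+I)^{1/2}.
\]
That is, $\omega(s)\le\big(1+\sqrt{1+\eta\im q}\,\big)\im g$. Given $s$, choose $\eta$ with $\eta|q_0(s+i\eta)|=12$. By (i), $\eta\im q\le18$, and so $\omega(s)\le C\im q_0$. Moreover,
\[
(\im q_0)^2=\tfrac12\big(|q_0^2|-\re q_0^2\big)\le(4\gamma-s^2)_++\eta^2+|s|\eta.
\]
Here $\eta\le12/\kappa$ by \eqref{kappa}, and $|s|\le2\sqrt\gamma+|q_0|$. So $\eta^2+|s|\eta\le C\kappa^2$. This proves the bound on $\omega$. Integration against the Poisson kernel gives the bound on $\im g$.
\end{proof}

\subsection{Variance bound}
Let $dA$ be area measure, and let $\norm b$ be the norm in $L^2(\Hp,dA)$. Define
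\[
K(z,\zeta)=\int\psi_z\overline{\psi_\zeta}\,d\omega=\frac{g(z)-\overline{g(\zeta)}}{z-\bar\zeta},
\]
and define $K_0$ in the same way from $\omega_0$. Put
\[
\Lambda(z,\zeta)=\frac1{|z-\bar\zeta|^2}+\frac{|K_0(z,\zeta)|\,(1+|K_0(z,\zeta)|)}{|q_0(z)|\,|q_0(\zeta)|}.
\]

\begin{lemma}\label{lem:Lambda}
The kernel $\Lambda$ defines an operator of norm at most $C$ on $L^2(\Hp)$. Moreover,
\begin{equation}\label{ratio}
\frac1{|z-\bar\zeta|^2}\Big(1+\frac{\im g_0(z)}{|q_0(\zeta)|}\Big)\le2\Lambda(z,\zeta).
\end{equation}
\end{lemma}
\begin{proof}
The kernel $|z-\bar\zeta|^{-2}$ on $\Hp$ and the kernel $|1-z\bar\zeta|^{-2}$ on the unit disc define bounded operators on $L^2(dA)$. This is classical, and follows from Schur's test with $(\im z)^{-1/2}$ and $(1-|z|^2)^{-1/2}$ (see \cite[Chapter 1]{HKZ}).

Write $z=\sqrt\gamma(m+1/m)$, where $m=m(z)$ maps $\Hp$ conformally onto the lower half of the unit disc. Then
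\[
g_0=-2\sqrt\gamma\,m,\qquad m'=-\frac m{q_0},\qquad K_0(z,\zeta)=\frac{2m(z)\overline{m(\zeta)}}{1-m(z)\overline{m(\zeta)}}.
\]
So the second term of $\Lambda$ is at most $8|m'(z)||m'(\zeta)|\,|1-m(z)\overline{m(\zeta)}|^{-2}$. The change of variables $z\mapsto m(z)$ proves the first claim.

Next, $q_0(z)-\overline{q_0(\zeta)}=(z-\bar\zeta)(1+K_0)$, so
\[
|q_0(z)|\le|q_0(\zeta)|+|z-\bar\zeta|(1+|K_0|).
\]
Multiply this by $\im g_0(z)/(|q_0(z)||q_0(\zeta)|)$. On the right side, use $\im g_0(z)\le|q_0(z)|$ in the first term and $\im g_0(z)\le|z-\bar\zeta||K_0|$ in the second. This gives \eqref{ratio}.
\end{proof}

\begin{lemma}\label{lem:energy}
Let $b\in L^2(\Hp)$ have compact support in $\Hp$, and put $\ell(z)=\min\{\eta,(|q_0(z)|+\kappa)^{-1}\}$.
\begin{itemize}
\item[\rm(i)] We have $\displaystyle\int\Big(\int\frac{\ell(z)|b(z)|}{|z-x|^2}\,dA(z)\Big)^2d\omega(x)\le C\norm b^2$.
\item[\rm(ii)] If $b$ vanishes outside $\G$, then $\displaystyle\Var S\Big(\int b(z)\psi_z\,dA(z)\Big)\le C\tau\norm b^2$.
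\end{itemize}
\end{lemma}
\begin{proof}
(i) For real $x$,
\[
\frac1{|z-x|^2|\zeta-x|^2}\le\frac2{|z-\bar\zeta|^2}\Big(\frac1{|z-x|^2}+\frac1{|\zeta-x|^2}\Big).
\]
Expand the square and use symmetry, together with $\ell(z)\int|z-x|^{-2}d\omega(x)\le\im g(z)$. The left side of (i) is then at most
\[
4\iint\frac{|b(z)||b(\zeta)|}{|z-\bar\zeta|^2}\,\frac{\im g(z)}{|q_0(\zeta)|+\kappa}\,dA(z)\,dA(\zeta).
\]
Lemma~\ref{lem:local}(ii) and Lemma~\ref{lem:Lambda} bound this by $C\norm b^2$.

(ii) Let $\psi=\int b(z)q(z)^{-1}\psi_z\,dA(z)$. By \eqref{eigen}, $\Theta\psi=\int b\psi_z\,dA+\mathrm{const}$. By Lemma~\ref{lem:loop}, it is enough to show that $\En(\psi)\le C\norm b^2$.

On $\G$ we have $1/|q|\le2/|q_0|\le4\ell$, by Lemma~\ref{lem:local}(i) and \eqref{kappa}. So (i) bounds $\int|\psi'|^2d\omega$. The other two terms of $\En(\psi)$ add up to
\[
\iint\frac{b(z)\overline{b(\zeta)}}{q(z)\overline{q(\zeta)}}\,\big(K(z,\zeta)+K(z,\zeta)^2\big)\,dA(z)\,dA(\zeta).
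\]
Since $\im g_0(z)+\im g_0(\zeta)\le|g_0(z)-\overline{g_0(\zeta)}|$, Lemma~\ref{lem:local}(i) gives $|K|\le\frac32|K_0|$ on $\G\times\G$. The integrand therefore has modulus at most $C|b(z)||b(\zeta)|\Lambda(z,\zeta)$, and Lemma~\ref{lem:Lambda} applies.
\end{proof}

\begin{proof}[Proof of \eqref{main}]
Step 1. Let $f\in C_c^\infty(\R)$ be real and put $\hat f(t)=\int f(x)e^{itx}dx$, so that $[f]^2=\int|t||\hat f(t)|^2dt$. Define
\[
b(z)=-\frac1{\pi^2}\int_0^\infty t\hat f(t)e^{-it\bar z}dt,\qquad F_b(x)=\int_\Hp b(z)\,\eta\,\psi_z(x)^2\,dA(z).
\]
We have $\psi_z(x)^2=-\int_0^\infty te^{it(z-x)}dt$. Plancherel's formula in the variable $s$ then gives
\[
F_b(x)=\frac1{2\pi}\int_0^\infty\hat f(t)e^{-itx}dt,\qquad f=2\re F_b,\qquad\norm b^2=\frac{[f]^2}{2\pi^3}.
\]
Also $|b(z)|\le C_f(1+\eta)^{-2}$, so the integral defining $F_b$ converges absolutely, with a bound independent of $x$. By bounded convergence, it suffices to prove
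\begin{equation}\label{Fb}
\Var S(F_b)\le C\tau\norm b^2
\end{equation}
for an arbitrary bounded $b$ with compact support in $\Hp$.

Step 2. Write $b=b_1+b_2$, where $b_1$ is the restriction of $b$ to $\{\eta|q_0|<48\}$. On that set $\eta\le C\ell$, by \eqref{kappa}. So \eqref{L2} and Lemma~\ref{lem:energy}(i) give \eqref{Fb} for $b_1$.

For $b_2$ we use the area form of Cauchy's formula for a derivative,
\[
\eta\psi_z^2=-\eta\,\partial_z\psi_z=-\frac{32}{\pi\eta^3}\int_{|\zeta-z|<\eta/2}\overline{(\zeta-z)}\,\psi_\zeta\,dA(\zeta).
\]
It gives $F_{b_2}=\int\tilde b(\zeta)\psi_\zeta\,dA(\zeta)$, where $\tilde b$ has compact support and
\[
|\tilde b(\zeta)|\le C\int\frac{|b(z)|}{|z-\bar\zeta|^2}\,dA(z).
\]
Hence $\norm{\tilde b}\le C\norm b$. If $|\zeta-z|<\eta/2$, then $\im\zeta\ge\eta/2$ and $|q_0(\zeta)|\ge|q_0(z)|/2$. So $\tilde b$ vanishes outside $\G$, and Lemma~\ref{lem:energy}(ii) gives \eqref{Fb} for $b_2$.

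Step 3. Let $[f]<\infty$. Since $C_c^\infty(\R)$ is dense for this seminorm, there are $f^{(k)}\in C_c^\infty(\R)$ with $[f-f^{(k)}]\to0$. Along a subsequence, $f^{(k)}(x)-f^{(k)}(y)\to f(x)-f(y)$ almost everywhere. Write the variance as $\frac12\Ex|S-S'|^2$, with $S'$ an independent copy of $S$, and apply Fatou's lemma. The proof is complete.
\end{proof}

\subsection{Central limit theorem}
\begin{proof}[End of the proof of Theorem~\rm\ref{thm:main}]
Let $W_N(f)$ be the left side of \eqref{CLT-low}. By \eqref{main} and scale invariance, $\Ex W_N(f)^2\le C[f]^2$. The known case of \eqref{CLT-low} then shows that $v(f)\le C[f]^2$ for $f\in C_c^\infty(\R)$.

For general $f$, take $f^{(k)}$ as in Step 3. By the Sobolev embedding, $f^{(k)}\to f$ modulo constants in $L^p[-2,2]$ for every $p<\infty$. So each coefficient $f^{(k)}_n$, $n\ge1$, converges to $f_n$. Fatou's lemma gives $v(f-f^{(k)})\le C[f-f^{(k)}]^2$, and thus $v(f^{(k)})\to v(f)<\infty$. Since also $\sup_N\Ex W_N(f-f^{(k)})^2\to0$, the approximation theorem \cite[Theorem 3.2]{B} extends \eqref{CLT-low} to $f$.
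\end{proof}

\begin{remark}\label{rem:optimal}
Every function on $[-2,2]$ with $v(f)<\infty$ has an extension to $\R$ with $[f]<\infty$. Indeed, take the map $m$ above with $\gamma=1$. The harmonic function $\frac12f_0+\sum_{n\ge1}f_n\re m(z)^n$ has finite Dirichlet integral on $\Hp$, and its trace on $\R$ is such an extension. So Theorem~\ref{thm:main} imposes no condition on $f|_{[-2,2]}$ beyond finiteness of the limiting variance.
\end{remark}

\section{High temperature case}
In this section $\beta=2c/N$ with $c$ fixed, $N$ is large, and constants may depend on $c$.

\subsection{Mean measure}
\begin{lemma}\label{lem:mean}
Uniformly in $x\in\R$,
\[
\mu_N(x)=\nu_c(x)\,(1+|x|)^{-\beta}\big(1+O(N^{-1/2})\big).
\]
Moreover, $\nu_c(x)\asymp(1+|x|)^{2c}e^{-x^2/2}$ and $|\nu_c'(x)|\le C(1+|x|)\nu_c(x)$.
\end{lemma}
\begin{proof}
Let $\Ex'$ and $\mu'$ refer to the ensemble with $N-1$ points and the same $\beta$. Put $k=\beta/2$, $\gamma=k(N-1)$ and $\Phi(z)=\prod_{j<N}(z-\lambda_j)^{-k}$. Then $\mu_N(x)$ is proportional to $e^{-x^2/2}\Ex'|\Phi(x)|^{-2}$.

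Step 1. We use the Markov--Krein relation (cf.\ \cite{NTT2}). In the matrix model of \cite{DE}, the spectral weights $w_j$ have the Dirichlet distribution with all parameters equal to $k$, and they are independent of the eigenvalues. The sum $\sum_jw_j\lambda_j$ is the first diagonal entry, a standard Gaussian variable. The Dirichlet average of $(z-\sum_jw_j\lambda_j)^{-\gamma}$ equals $\Phi(z)$. With $\varphi$ the standard Gaussian density, it follows that for $z\in\Hp$,
\[
\Ex'\Phi(z)=u_\gamma(z),\qquad u_a(z):=\int(z-y)^{-a}\varphi(y)\,dy=\frac{(-i)^a}{\Gamma(a)}\int_0^\infty t^{a-1}e^{-t^2/2+izt}dt.
\]
By \eqref{nuc}, $\nu_c(x)$ is proportional to $e^{-x^2/2}|u_c(x)|^{-2}$. Shifting the contour gives $u_a(x)=\int(x-y+i)^{-a}\varphi(y-i)\,dy$ for real $x$. Hence
\[
U_a(x):=(1+|x|)^au_a(x)
\]
is holomorphic in $a$, and bounded uniformly for $x\in\R$ and $a$ in a compact subset of $\{\re a>0\}$. Cauchy's estimate gives $U_\gamma=U_c+O(1/N)$.

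Step 2. Let $Y(y)=\log\frac{x-y+i0}{1+|x|}$. We claim that $\int e^{|Y|/2}d\mu'\le C$, uniformly in $x$. The density $\mu'$ is bounded by Lemma~\ref{lem:local}(ii), and its second moment is $1+k(N-2)\le1+c$. Outside the set $J=\{y:|x-y|<(1+|x|)/4\}$ we have $e^{|Y|/2}\le C(1+|y|)^{1/2}$. Also $\mu'(J)\le C(1+|x|)^{-2}$. By H\"older's inequality, the integral over $J$ is at most
\[
C(1+|x|)^{1/2}\Big(\int|x-y|^{-3/4}d\mu'(y)\Big)^{2/3}\mu'(J)^{1/3}\le C.
\]
This proves the claim.

Put $W=k\sum_{j<N}Y(\lambda_j)$, so that $\Phi(x+i0)=(1+|x|)^{-\gamma}e^{-W}$. For $8k\le1$ we have $e^{4k|Y|}\le1+8ke^{|Y|/2}$. So parts (iii) and (i) of Lemma~\ref{lem:three} give
\[
\Ex'e^{4|W|}\le C,\qquad\Ex'|W-\Ex'W|^2\le C/N.
\]
In particular, $\Ex'W=O(1)$, and the identity $\Ex'\Phi=u_\gamma$ extends to the real line by dominated convergence. By the Cauchy--Schwarz inequality,
\[
U_\gamma(x)=\Ex'e^{-W}=e^{-\Ex'W}+O(N^{-1/2}),\qquad\Ex'e^{2\re W}=e^{2\re\Ex'W}+O(N^{-1/2}).
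\]
Combining this with Step 1, we find that $|U_c|\asymp1$ and
\[
\Ex'|\Phi(x)|^{-2}=(1+|x|)^{2\gamma}|U_c(x)|^{-2}\big(1+O(N^{-1/2})\big).
\]
As $2\gamma=2c-\beta$, the first assertion holds up to a factor independent of $x$. Integrating over $x$ shows that this factor is $1+O(N^{-1/2})$. The assertions on $\nu_c$ follow from $|U_c|\asymp1$ and $u_c'=-cu_{c+1}$.
\end{proof}

\subsection{Central limit theorem}
Consider beta Dyson's Brownian motions
\[
d\lambda_i(t)=db_i(t)+\frac\beta2\sum_{j\ne i}\frac{dt}{\lambda_i(t)-\lambda_j(t)},\qquad\lambda_i(0)=0,
\]
where the $b_i$ are independent standard Brownian motions, as in \cite{NTT}. For $t>0$, the points $\lambda_i(t)/\sqrt t$ have the law \eqref{GbE}, up to their order. Put
\[
X_N(t,f)=\sqrt N\Big(\frac1N\sum_if\big(\lambda_i(t)/\sqrt t\big)-\bra{\nu_c,f}\Big).
\]

\begin{theorem}\label{thm:process}
The family $X_N(t,f)$, indexed by $t>0$ and real $f\in L^2(\nu_c)$, converges in finite dimensional distributions to a centered Gaussian family with covariance
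\[
\Ex[X(s,f)X(t,g)]=\sum_{n\ge0}\frac{a_n(f)a_n(g)}{n+1}\Big(\frac st\Big)^{(n+1)/2},\qquad s\le t.
\]
\end{theorem}
\begin{proof}
For polynomials, this is the process version of the main theorem of \cite[Section 2.2]{NTT}, rewritten in the basis of primitives of the $\tilde p_n$. Lemma~\ref{lem:mean} gives $\mu_N\le C\nu_c$ and $\norm{\mu_N/\nu_c-1}_{L^2(\nu_c)}\le CN^{-1/2}$. Together with Lemma~\ref{lem:three}(i), this yields
\begin{equation}\label{L2high}
\Ex X_N(t,f)^2\le\bra{\mu_N,f^2}+N\bra{\mu_N-\nu_c,f}^2\le C\bra{\nu_c,f^2}.
\end{equation}
Hence $\sigma_c^2(f)\le C\bra{\nu_c,f^2}$ for polynomials. By the bounds on $\nu_c$ in Lemma~\ref{lem:mean}, polynomials are dense in $L^2(\nu_c)$ and each $a_n$ is continuous on this space. By Fatou's lemma, the bound on $\sigma_c^2$ holds on all of $L^2(\nu_c)$. So the covariance is continuous in $f$ and $g$. Now \eqref{L2high} and \cite[Theorem 3.2]{B} extend the convergence from polynomials to $L^2(\nu_c)$.
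\end{proof}

\begin{proof}[Proof of Theorem~\rm\ref{thm:high}]
Part (i) is the case $t=1$ above. For (ii) we compare the law $\Prob_N$ in \eqref{GbE} with $Q_N=\nu_c^{\otimes N}$. Much finer comparisons of this kind are given in \cite{DGR}.

Mehta's formula \cite{M},
\[
Z_N=(2\pi)^{N/2}\prod_{j=1}^N\frac{\Gamma(1+jc/N)}{\Gamma(1+c/N)},
\]
shows that $\log Z_N=N\theta+O(1)$ for a constant $\theta$. The relative entropy is therefore $H(Q_N|\Prob_N)=N\delta+O(1)$, where
\[
\delta=\theta+\int\Big(\log\nu_c(x)+\frac{x^2}2\Big)d\nu_c(x)-c\iint\log|x-y|\,d\nu_c(x)d\nu_c(y).
\]
On the other hand, Lemma~\ref{lem:mean} and the bound $\iint T^2d\mu\,d\mu\le1/(N-1)$ give $H(\Prob_N|Q_N)=-N\delta+o(N)$. Relative entropy is nonnegative, so $\delta=0$ and $H(Q_N|\Prob_N)\le C$. The entropy inequality then gives $Q_N(E)\le(C+\log2)/\log(1/\Prob_N(E))$ for every event $E$.

Suppose that $\sqrt N(\bra{L_N,f}-b_N)$ is tight under $\Prob_N$. By the last inequality, it is tight under $Q_N$. Let $\xi,\xi'$ be independent with law $\nu_c$, and let $\phi\ge0$ be the characteristic function of $f(\xi)-f(\xi')$. Tightness gives $t>0$ such that $\phi(t/\sqrt N)^N\ge1/2$ for all large $N$. Then $N(1-\phi(t/\sqrt N))\le\log2$, and Fatou's lemma yields $\Ex(f(\xi)-f(\xi'))^2<\infty$. Thus $f\in L^2(\nu_c)$.
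\end{proof}

\section{The case $\beta\ge4$}
In this section $\beta\ge4$ is fixed. Let $\Pi$ be the $\mathrm{Sine}_\beta$ process, which is stationary with intensity $1/(2\pi)$. Write $\Pi(\phi)$ for the sum of $\phi$ over its points. We use three known facts.
\begin{itemize}
\item[(a)] The points $2N\lambda_i/\sqrt c$ converge in distribution to $\Pi$ \cite{VV}.
\item[(b)] If $e^{i\theta_1},\dots,e^{i\theta_n}$ form the circular beta ensemble, with $\theta_j\in(-\pi,\pi]$, then the points $n\theta_j$ converge in distribution to $\Pi$ \cite{KS,N}.
\item[(c)] The process $\Pi$ is tail trivial \cite{AS}. In particular, it is ergodic under every nonzero translation.
\end{itemize}

The obstruction is an oscillation at the frequency of the mean spacing. It is suggested by the conjectured asymptotics of the pair correlation function (see \cite{QV}). Fix a nonnegative $\chi\in C_c^\infty(-1,1)$ with $\int\chi=1$. For $L\ge\pi$, put
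\[
\varphi_L(x)=e^{-ix}\chi(x/L),\qquad\phi_L(x)=\varphi_L(x)-\varphi_L(x+\pi)=e^{-ix}\chi_L(x).
\]
Here $\chi_L(x)=\chi(x/L)+\chi((x+\pi)/L)$ is nonnegative, is supported in $[-2L,2L]$, and has integral $2L$.

\begin{lemma}\label{lem:peak}
As $L\to\infty$, $\Ex|\Pi(\phi_L)|^2/L\to\infty$.
\end{lemma}
\begin{proof}
For $\beta=4$, the explicit two-point function \cite{M} gives
\[
\Var\Pi(\phi)=\frac1{4\pi^2}\int|\hat\phi(t)|^2\Sigma(t)\,dt,
\]
where $\Sigma\ge0$, and $\Sigma(t)=\frac{|t|}2-\frac{|t|}4\log\big|1-|t|\big|$ for $|t|\le2$. For $|t-1|\le1/(2L)$ we have $|\hat\phi_L(t)|\ge2L\cos1$. So the variance is at least a positive constant times $L\log L$.

Let $\beta>4$. We recall the following description of the circular ensemble from \cite[Sections 1 and 2]{KS}. There are independent rotation invariant variables $\alpha_j$ in the unit disc, with $\Ex|\alpha_j|^2=2/(\beta(j+1)+2)$, which define Blaschke products
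\[
B_0(z)=z,\qquad B_{j+1}(z)=z\,\frac{B_j(z)-\bar\alpha_j}{1-\alpha_jB_j(z)}.
\]
For an independent uniform angle $\vartheta$, the solutions of $B_{n-1}(e^{i\theta})=e^{i\vartheta}$ form the ensemble with $n$ points. The continuous argument $\Psi_l(\theta)$ of $B_l(e^{i\theta})/B_l(1)$, with $\Psi_l(0)=0$, satisfies $\Ex|\Psi_l(\theta)|=(l+1)|\theta|$.

Expanding the recursion in powers of $\alpha_j$ and using rotation invariance, we get for $1\le l<n$,
\[
\Ex[B_{n-1}(z)\mid\alpha_0,\dots,\alpha_{l-1}]=r\,z^{n-1-l}B_l(z),\qquad r=\prod_{j=l+1}^{n-1}\Big(1+\frac2{\beta j}\Big)^{-1}\ge\Big(\frac ln\Big)^{2/\beta}.
\]
Let $F_n=\sum_j\phi_L(n\theta_j)$, with $n>L$. Averaging over $\vartheta$ and integrating by parts gives
\[
\Ex_\vartheta[F_ne^{i\vartheta}]=\frac1{2\pi i}\int\phi_L(n\theta)\,dB_{n-1}(e^{i\theta})=\frac i{2\pi}\int\phi_L'(x)B_{n-1}(e^{ix/n})\,dx.
\]
Consequently,
\[
\Ex|F_n|\ge\big|\Ex[F_ne^{i\vartheta}\overline{B_l(1)}]\big|=\frac r{2\pi}\Big|\int\phi_L'(x)e^{ix}\,\Ex\big[e^{i\Psi_l(x/n)-i(l+1)x/n}\big]dx\Big|.
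\]
Take $l=\lfloor\delta n/L\rfloor$. For large $n$ and $|x|\le2L$, the last expectation differs from $1$ by at most $2(l+1)|x|/n\le5\delta$. Also $\int\phi_L'e^{ix}dx=-2iL$ and $\int|\phi_L'|\le CL$. For a small $\delta$ depending only on $\chi$, we obtain
\[
\liminf_{n\to\infty}\Ex|F_n|\ge\frac L{2\pi}\Big(\frac\delta L\Big)^{2/\beta}.
\]
The variables $\sum_j\chi_L(n\theta_j)$ dominate $|F_n|$. They converge in distribution to $\Pi(\chi_L)$ and have the same mean as this limit, so they are uniformly integrable. By (b), $\Ex|\Pi(\phi_L)|$ satisfies the same lower bound. Since $2-4/\beta>1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\rm\ref{thm:false}]
We use the classical combination of uniform boundedness and random signs. Let $\mathcal X$ be the Banach space of continuous complex functions vanishing outside $[-1,1]$ for which $\norm f_{\mathcal X}=[f]+\sup|f|$ is finite. Let $\Delta_N(f)$ be the difference of two independent copies of $\sum_if(\lambda_i/\sqrt c)$.

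Suppose that the theorem is false. Then $(\Delta_N(f))_N$ is tight for every $f\in\mathcal X$. Put $\varepsilon=1/48$. The sets
\[
\Big\{f:\sup_N\Prob(|\Delta_N(f)|>m)\le\varepsilon/2\Big\},\qquad m=1,2,\dots,
\]
are closed and cover $\mathcal X$. By Baire's theorem, one of them contains a ball. By linearity, there is $M$ such that
\[
\Prob\big(|\Delta_N(f)|>M\norm f_{\mathcal X}\big)\le\varepsilon\qquad\text{for all $N$ and all $f\in\mathcal X$}.
\]

For $\varphi\in C_c^\infty(\R)$, apply this to $f(x)=\varphi(2Nx)$. Its norm is $\norm\varphi_*:=[\varphi]+\sup|\varphi|$, which does not depend on $N$. By (a), $\Prob(|\Pi(\varphi)-\Pi'(\varphi)|>M\norm\varphi_*)\le\varepsilon$, where $\Pi'$ is an independent copy of $\Pi$. By stationarity, the same holds with $\Pi(\varphi(\cdot+\pi))$ in place of $\Pi(\varphi)$. Therefore
\begin{equation}\label{weak}
\Prob\big(|\Pi(\varphi-\varphi(\cdot+\pi))|>2M\norm\varphi_*\big)\le2\varepsilon.
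\end{equation}

Now take $\varphi=\sum_{j=1}^m\epsilon_j\varphi_L(\cdot-2jL)$, with independent uniform signs $\epsilon_j$. The summands have disjoint supports, and $[\varphi]^2\le2\pi\norm\varphi_2\norm{\varphi'}_2$. Hence $4\norm\varphi_*^2\le C_1mL$, with $C_1$ depending only on $\chi$. Put $Y_j=\Pi(\phi_L(\cdot-2jL))$. Then \eqref{weak} gives
\[
\Prob\Big(\Big|\sum_j\epsilon_jY_j\Big|^2>C_1M^2mL\Big)\le2\varepsilon.
\]
Given $\Pi$, the Paley--Zygmund inequality shows that $|\sum_j\epsilon_jY_j|^2\ge\frac12\sum_j|Y_j|^2$ with probability at least $1/12$. Thus
\[
\Prob\Big(\frac1m\sum_{j=1}^m|Y_j|^2>2C_1M^2L\Big)\le24\varepsilon=\frac12.
\]
By (c) and the ergodic theorem, the average converges almost surely to $\Ex|\Pi(\phi_L)|^2$ as $m\to\infty$. So $\Ex|\Pi(\phi_L)|^2\le2C_1M^2L$ for all $L\ge\pi$, which contradicts Lemma~\ref{lem:peak}. The proof is complete.
\end{proof}

\begin{remark}
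The condition $\beta\le2$ enters Section 3 through Lemma~\ref{lem:neg}, whose starting point is that $|x-y|^\beta$ is conditionally negative definite. This fails for $\beta>2$. The lower bound of order $L^{2-4/\beta}$ found above gives no obstruction for $\beta<4$. We expect the CLT for all $f$ with $[f]<\infty$ to remain true for $2<\beta<4$, but we have not proved this.
\end{remark}

\end{document}
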